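\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introfibered}{Theorem~\ref{thm:fibered}}
\newtheorem*{introknots}{Theorem~\ref{thm:knots}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bbe}{\boldsymbol{\beta}}
\newcommand{\HFK}{\widehat{\operatorname{HFK}}}
\newcommand{\HFL}{\widehat{\operatorname{HFL}}}
\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\rank}{rank}

\title{Rank Bounds in Link Floer Homology from Boundary Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

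\begin{abstract}
By counting boundary degenerations with weights, we give a short proof of Binns--Dey's lower bound for the next-to-top term of the knot Floer homology of a fibered link. The proof uses neither contact geometry nor any analysis of the monodromy. For knots it does not require a fibration, and so it also proves Sivek's conjecture for knots in rational homology spheres.
\end{abstract}

\maketitle

\section{Introduction}

Link Floer homology, defined by Ozsv\'ath--Szab\'o~\cite{OSlinks}, assigns a multi-graded vector space to a link. Its top Alexander grading is well understood, and has rank one for fibered links. Much less is known one grading lower. The purpose of this paper is to give a simple proof of the following theorem of Binns--Dey~\cite[Theorem 4.1]{BD}, whose $n=1$ case is due to Baldwin--Vela-Vick~\cite{BVV}.

\begin{introfibered}
If $L$ is a non-trivial fibered link with $n$ components in a rational homology sphere, then
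\[\rank\HFK\Big(L,\frac{n-2-\chi(L)}{2}\Big)\geq n.\]
\end{introfibered}

In this statement $\chi(L)$ is the Euler characteristic of the fiber, which is maximal among Seifert surfaces. The theorem holds over $\Z_2$, $\Q$ and $\Z$, for every coherent system of orientations.

The proofs in~\cite{BVV,BD} represent the extremal generator by a contact or transverse invariant, and show or quote that this representative is non-zero in homology. For links the invariant is the BRAID invariant~\cite{BVVV} and the non-vanishing theorem is due to Tovstopyat-Nelip~\cite{TN}. They then pass to a mirror if needed, find an arc that the monodromy sends to the left, and produce a bigon from it.

We need none of these steps, and we use no result of~\cite{BVV} or~\cite{BD}. Instead we weight each holomorphic disk by a power of a variable $t$, which can only lower the rank of homology. The usual analysis behind $\partial^2=0$ computes a composition of maps from the top grading to the next one and back. The answer is a count of boundary degenerations, and suitable weights make it invertible. For $n\geq2$ this takes a few lines in an arbitrary Heegaard diagram. For $n=1$ it takes one explicit diagram and a $2\times2$ determinant.

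The argument for knots also applies without a fibration.

\begin{introknots}
If $K$ is a null-homologous knot of genus $g\geq1$ in a rational homology sphere, then
\[\rank\HFK(K,g-1)\geq\rank\HFK(K,g).\]
\end{introknots}

For knots in $S^3$ this answers questions of Baldwin--Vela-Vick and of Sivek~\cite[Questions 1.12 and 1.13]{BVV}. Earlier partial results include those of Ni~\cite{Ni}, Binns--Wan~\cite{BW} and Zhu~\cite{Zhu}.

Several of our tools are borrowed. Basepoint maps and their commutation relations appear in work of Sarkar~\cite{Sarkarmoving} and, with twisted coefficients, of Baldwin--Levine~\cite{BL}. Lambert-Cole~\cite{LC} organizes them into a Clifford module. Heegaard surfaces that contain a Seifert surface are standard, see~\cite{BVV,BW}, and arcs lifted from a disk to its branched double cover are used by Auroux--Grigsby--Wehrli~\cite{AGW}. To our knowledge the application to the next-to-top term, and the quadratic weight that handles knots, are new.

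Section~\ref{sec:review} lists the standard facts that we quote, and Section~\ref{sec:weights} introduces the weighted maps. Theorem~\ref{thm:fibered} is proved in Section~\ref{sec:fibered} and Theorem~\ref{thm:knots} in Section~\ref{sec:knots}.

\section{A Brief Review of Link Floer Homology}\label{sec:review}

Throughout, $Y$ is a rational homology sphere and $\F$ is $\Z_2$ or $\Q$. Ranks over $\Z$ equal ranks over $\Q$, so they need no separate treatment.

Let $(\Sigma,\bal,\bbe,\mathbf w,\mathbf z)$ be an admissible Heegaard diagram for a null-homologous link $L\subset Y$. We always use \emph{at least two} pairs of basepoints. We call the components of $\Sigma\setminus\bal$ and $\Sigma\setminus\bbe$ the \emph{$\alpha$-regions} and \emph{$\beta$-regions}. Each contains one $w$ basepoint and one $z$ basepoint, and is a domain from any generator to itself. An $\alpha$-region never equals a $\beta$-region as a $2$-chain: its boundary would then vanish, so it would be $\Sigma$ and contain every basepoint. Since $H_2(Y;\Q)=0$, every periodic domain is a rational combination of $\alpha$- and $\beta$-regions. Here periodic domains are allowed to cover basepoints.

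For a domain $D$ of Maslov index one, let $c(D)\in\Z$ count its holomorphic representatives modulo translation, with signs given by any coherent system of orientations~\cite[Section 2]{Sarkarsigns}. Set $c(D)=0$ for all other $D$. If $c(D)\neq0$ then $D\geq0$. The differential $\partial$ counts the domains that avoid all basepoints. We quote three facts.

\subsection*{Gradings}
Any two generators $\x,\y$ are joined by a domain $D$ with rational coefficients, and their $i$th Alexander gradings satisfy
\[A_i(\x)-A_i(\y)=\sum_{z\in L_i}n_z(D)-\sum_{w\in L_i}n_w(D).\]
With one pair of basepoints on each component $L_i$, the homology is $\HFL(L)$. Retaining only the grading $A=\sum A_i$ gives $\HFK(L)$. With two pairs of basepoints on a knot $K$, the homology is $\HFK(K)\otimes V$, where $V$ has one generator in each of the Alexander gradings $0$ and $-1$. See~\cite{OSlinks} and~\cite[Section 2]{Sarkarsigns}. The ranks of the groups $\HFK(K,i)$ do not depend on the orientation of $K$~\cite{OSknots}.

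\subsection*{The top term}
If $L$ is fibered with $n$ components, then $\HFK(L)$ has rank one in grading $\frac{n-\chi(L)}2$ and vanishes in higher gradings~\cite{OScontact,Juhasz}. The statement over $\Q$ follows from that over $\Z_2$ by the universal coefficient theorem.

\subsection*{Boundary degenerations}
For a domain $D$ from $\x$ to $\y$ put
\[\kappa(D)=\sum c(D_1)c(D_2),\]
where the sum runs over all generators $\uu$ and all decompositions $D=D_1+D_2$ with $D_1$ from $\x$ to $\uu$ and $D_2$ from $\uu$ to $\y$. Then
\begin{equation}\label{eq:ends}
\kappa(D)\text{ is }\begin{cases}\text{odd}&\text{if $\x=\y$ and $D$ is an $\alpha$-region or a $\beta$-region,}\\ \text{zero}&\text{otherwise.}\end{cases}
\end{equation}
This is the count of ends of index two moduli spaces in~\cite[Lemma 4.3 and Theorem 5.5]{OSlinks}. In the second case every end is a broken disk, so the signed count vanishes~\cite[Section 2]{Sarkarsigns}. In the first case the remaining ends are boundary degenerations, and there is an odd number of them. As we use only this parity, we never need to orient boundary degenerations.

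\section{Weighted Basepoint Maps}\label{sec:weights}

A \emph{weight} is an integer-valued function $q$ on domains. Its value may depend on the two generators that the domain joins. Given a set $S$ of basepoints, say that a domain has \emph{type $S$} if its multiplicity is one at the points of $S$ and zero at all other basepoints. On the $\F(t)$-vector space spanned by the generators, define
\[\partial_S\,\x=\sum_{\y}\ \sum_{\substack{D\text{ from }\x\text{ to }\y\\ D\text{ of type }S}}c(D)\,t^{q(D)}\,\y.\]
The sum is finite by admissibility. We write
\[\partial_t=\partial_\emptyset,\qquad\Phi_w=\partial_{\{w\}},\qquad\Psi_z=\partial_{\{z\}},\qquad H_{w,z}=\partial_{\{w,z\}}.\]
Thus $\Phi_w$ raises the Alexander grading of its component by one and $\Psi_z$ lowers it by one, while $\partial_t$ preserves all Alexander gradings.

Call $q$ \emph{additive for $(\x,S)$} if $q(D_1+D_2)=q(D_1)+q(D_2)$ whenever $D_1$ and $D_2$ are consecutive non-negative domains, $D_1$ starts at $\x$, and $D_1+D_2$ has type $S$.

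\begin{lemma}\label{lem:relations}
Each identity below holds provided that $q$ is additive for $(\x,S)$, where $S$ is the set displayed on its left.
\begin{align*}
\emptyset&:&\partial_t^2\,\x&=0,\\
\{w\}&:&(\partial_t\Phi_w+\Phi_w\partial_t)\,\x&=0,\\
\{z\}&:&(\partial_t\Psi_z+\Psi_z\partial_t)\,\x&=0,\\
\{w,z\}&:&(\Phi_w\Psi_z+\Psi_z\Phi_w+\partial_tH_{w,z}+H_{w,z}\partial_t)\,\x&=\sum_P\kappa(P)\,t^{q(P)}\,\x.
\end{align*}
The last sum runs over the $\alpha$- and $\beta$-regions $P$ that contain both $w$ and $z$, viewed as domains from $\x$ to itself.
\end{lemma}

\begin{proof}
Each left side is $\sum_{S=S_1\sqcup S_2}\partial_{S_2}\partial_{S_1}\x$. By additivity its coefficient at $\y$ is $\sum\kappa(D)t^{q(D)}$, summed over the domains $D$ of type $S$ from $\x$ to $\y$. Now apply~\eqref{eq:ends}.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $W$ be the span of the generators in one Alexander grading or multi-grading, and suppose that $\partial_t^2=0$ on $W$. Then
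\[\dim_{\F(t)}H_*(W,\partial_t)\leq\dim_{\F}H_*(W,\partial),\]
and the two sides have the same parity.
\end{lemma}

\begin{proof}
Each side is the number of generators minus twice the rank of the differential. The matrix of $\partial_t$ has entries in $\F[t^{\pm1}]$ and becomes that of $\partial$ at $t=1$. Hence $\rank\partial_t\geq\rank\partial$.
\end{proof}

\section{A Rank Bound for Fibered Links}\label{sec:fibered}

This section proves the main theorem.

\begin{theorem}\label{thm:fibered}
If $L$ is a non-trivial fibered link with $n$ components in a rational homology sphere, then
\[\rank\HFK\Big(L,\frac{n-2-\chi(L)}{2}\Big)\geq n.\]
\end{theorem}

We treat $n\geq2$ with a weight that is linear in the domain, and $n=1$ with a quadratic one.

\subsection{Two or more components}
Let $e_1,\dots,e_n$ be the standard basis for the Alexander multi-gradings.

\begin{proposition}\label{prop:links}
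Suppose that $L$ has $n\geq2$ components, that $\HFL(L,h)$ has odd rank, and that $\HFL(L,h+e_i)=0$. Then $\HFL(L,h-e_i)\neq0$.
\end{proposition}

\begin{proof}
Take any admissible diagram with one pair of basepoints on each component, and let $w,z$ be the pair on $L_i$. They lie in a common $\alpha$-region $P_\alpha$ and a common $\beta$-region $P_\beta$. Since $P_\alpha\neq P_\beta$, there is a point $p$ with $n_p(P_\alpha)\neq n_p(P_\beta)$. The weight $q=n_p$ is always additive. By Lemma~\ref{lem:relations}, the chain map $\Phi_w\Psi_z+\Psi_z\Phi_w$ is homotopic to the map
\[\x\longmapsto\big(\kappa(P_\alpha)t^{n_p(P_\alpha)}+\kappa(P_\beta)t^{n_p(P_\beta)}\big)\x.\]
The coefficients $\kappa$ are odd and the exponents differ, so this map is invertible. Hence $\Phi_w\Psi_z+\Psi_z\Phi_w$ is an isomorphism on $\partial_t$-homology.

By Lemma~\ref{lem:rank}, the $\partial_t$-homology is non-zero in grading $h$ and zero in grading $h+e_i$. In grading $h$ it is therefore killed by $\Phi_w$, so $\Psi_z$ injects it into grading $h-e_i$. A second application of Lemma~\ref{lem:rank} gives $\HFL(L,h-e_i)\neq0$.
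\end{proof}

\subsection{One component}\label{subsec:knots}
Let $K\subset Y$ bound a Seifert surface $F$ of genus $g\geq1$, and put $N=2g+1$. Identify $F$ with the double cover of a disk $\Delta$ branched at $N$ points of its horizontal diameter, and call their preimages $v_1,\dots,v_N$ from left to right. Draw the vertical chord through each branch point, as in Figure~\ref{fig:disk}. The lower half of the $k$th chord lifts to an arc $a_k$, and the upper half lifts to an arc $b_k$. These two arcs cross once, at $v_k$, and there are no other intersections among the arcs.

\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[thick] (0,0) ellipse (4 and 1.5);
\foreach \p/\h/\k in {-2/1.299/1,0/1.5/2,2/1.299/3}{
  \draw[red,thick] (\p,0)--(\p,-\h) node[below] {$a_{\k}$};
  \draw[blue,thick] (\p,0)--(\p,\h) node[above] {$b_{\k}$};
  \fill (\p,0) circle (2pt) node[right] {$v_{\k}$};}
\foreach \p/\k in {-2.9/0,-1/1,1/2,2.9/3}{\node at (\p,0.55) {$R_{\k}^\pm$};}
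\fill (-4,0) circle (2pt) node[left] {$w^\pm$};
\fill (4,0) circle (2pt) node[right] {$z^\pm$};
\end{tikzpicture}
\caption{The disk $\Delta$ for $g=1$. Each object is labeled by its preimage in $F$.}\label{fig:disk}
\end{figure}

The arcs $a_k$ cut $F$ into two disks $F^+$ and $F^-$. The chords cut $\Delta$ into strips numbered $0,\dots,N$, and we write $R_k^\pm\subset F^\pm$ for the two lifts of the $k$th strip. The ends of the horizontal diameter lift to points $w^\pm\in R_0^\pm$ and $z^\pm\in R_N^\pm$ on $K$. Crossing a lower half-chord changes the sheet, so the arcs $b_k$ cut $F$ into the two disks
\[R_0^\pm\cup R_1^\mp\cup R_2^\pm\cup\dots\cup R_N^\mp.\]

Call a Heegaard diagram for $K$, with either orientation, \emph{adapted to $F$} if $F\subset\Sigma$, the basepoints are $w^\pm$ and $z^\pm$, and
\[\bal\cap F=\bigcup a_k,\qquad\bbe\cap F=\bigcup b_k.\]
Fix such a diagram. Let $P_\alpha^\pm$ and $P_\beta^\pm$ be its $\alpha$- and $\beta$-regions containing $w^\pm$. Then $z^\pm\in P_\alpha^\pm$ and, because $N$ is odd, $z^\mp\in P_\beta^\pm$. A combination of these four regions that vanishes at all four basepoints is thus a multiple of $P_\alpha^++P_\alpha^--P_\beta^+-P_\beta^-=0$. In particular the diagram is admissible.

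Let $T$ be the span of the generators that contain all of $v_1,\dots,v_N$. Let $C$ be the span of those that omit exactly one of these points.

\begin{proposition}\label{prop:knots}
The space $T$ consists of the generators in a single Alexander grading, above which there are no generators, and $C$ consists of those one grading lower. Moreover,
\[\dim H_*(C,\partial)\geq2\dim H_*(T,\partial).\]
\end{proposition}

To prove this we set up the weight and check its additivity in a lemma. For a domain $D$, let $m_k^\pm(D)$ be its multiplicity on $R_k^\pm$, and put
\[s_k=m_k^++m_k^-,\qquad d_k=m_k^+-m_k^-.\]
The quadrants at $v_k$ are $R_{k-1}^\pm$ and $R_k^\pm$, with the two lifts of each strip opposite one another. If $D$ goes from $\x$ to $\y$, the corner condition at $v_k$ therefore reads
\[s_k(D)-s_{k-1}(D)=\epsilon\big([v_k\in\x]-[v_k\in\y]\big),\]
where a bracket is $1$ if the statement inside holds and $0$ otherwise. The sign $\epsilon=\pm1$ is independent of $k$, since the local picture is the same at every $v_k$. Reflecting $\Delta$ from left to right changes $\epsilon$ and exchanges the names $w$ and $z$, which only reverses the orientation of $K$. So we may assume that $\epsilon=1$. Let $\rho_k(\x)$ be the number of indices $j>k$ with $v_j\notin\x$. Summing the corner conditions gives
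\begin{equation}\label{eq:strips}
s_k(D)=s_N(D)+\rho_k(\x)-\rho_k(\y).
\end{equation}

Next, the description of the four regions shows that
\begin{equation}\label{eq:regions}
d_k(P_\alpha^\pm)=\pm1,\qquad d_k(P_\beta^\pm)=\pm(-1)^k.
\end{equation}
The function $d_2$ is defined because $g\geq1$, and by~\eqref{eq:regions} the difference $d_0-d_2$ vanishes on every periodic domain. Hence there is an integer-valued function $f$ on generators such that
\[f(\x)-f(\y)=d_0(D)-d_2(D)\]
for every domain $D$ from $\x$ to $\y$. We give such a domain the weight
\[q(D)=d_1(D)\big(f(\y)+d_0(D)\big).\]

\begin{lemma}\label{lem:additive}
The weight $q$ is additive for $(\x,S)$ whenever $\rho_0(\x)+|S\cap\{z^+,z^-\}|\leq1$.
\end{lemma}

\begin{proof}
Let $D_1$ go from $\x$ to $\uu$ and $D_2$ from $\uu$ to $\y$, with both non-negative and $D_1+D_2$ of type $S$. Substituting $f(\uu)=f(\y)+d_0(D_2)-d_2(D_2)$, we find
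\[q(D_1+D_2)-q(D_1)-q(D_2)=d_0(D_1)\,d_1(D_2)+d_1(D_1)\,d_2(D_2).\]
For $k=0,1$, equation~\eqref{eq:strips} and the inequality $\rho_{k+1}(\uu)\leq\rho_k(\uu)$ give
\[s_k(D_1)+s_{k+1}(D_2)\leq s_N(D_1+D_2)+\rho_0(\x)\leq1.\]
So either $D_1$ vanishes on both $R_k^\pm$ or $D_2$ vanishes on both $R_{k+1}^\pm$. In either case $d_k(D_1)\,d_{k+1}(D_2)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:knots}]
Equation~\eqref{eq:strips} also holds for domains with rational coefficients. Taking $k=0$ gives
\[A(\x)-A(\y)=s_N(D)-s_0(D)=\rho_0(\y)-\rho_0(\x),\]
which proves the claim about gradings. In particular $\Phi_{w^\pm}$ vanishes on $T$. Also $\partial_t=\partial$ on $T$: a non-negative domain of type $\emptyset$ between generators of $T$ vanishes on $F$ by~\eqref{eq:strips}, so it has weight zero.

Now work over $\F(t)$. By Lemmas~\ref{lem:relations} and~\ref{lem:additive}, $\partial_t^2=0$ on $C$, and the two maps
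\[T\oplus T\xrightarrow{\ (\Psi_{z^+},\Psi_{z^-})\ }C\xrightarrow{\ (\Phi_{w^+},\Phi_{w^-})\ }T\oplus T\]
anticommute with $\partial_t$. The same lemmas show that their composition is homotopic to a map that acts on the two copies of each generator $\x$ by a $2\times2$ matrix. Each pair $(w,z)$ lies in exactly one of the four regions, so by~\eqref{eq:regions} this matrix is
\[\begin{pmatrix}\kappa(P_\alpha^+)\,t^{f(\x)+1}&\kappa(P_\beta^+)\,t^{-f(\x)-1}\\[2pt] \kappa(P_\beta^-)\,t^{f(\x)-1}&\kappa(P_\alpha^-)\,t^{-f(\x)+1}\end{pmatrix}.\]
Its determinant is an odd multiple of $t^2$ minus an odd multiple of $t^{-2}$, and so is non-zero. The composition is therefore an isomorphism on homology. It follows that $\dim H_*(C,\partial_t)\geq2\dim H_*(T,\partial)$, and Lemma~\ref{lem:rank} finishes the proof.
\end{proof}

The two propositions now give the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:fibered}]
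Suppose first that $n\geq2$, and let $h$ be the multi-grading of the generator of the top term. Proposition~\ref{prop:links} shows that $\HFL(L,h-e_i)\neq0$ for every $i$. These $n$ distinct multi-gradings all have total grading $\frac{n-2-\chi(L)}2$.

Suppose now that $L$ is a knot, with fiber $F$ and monodromy $\phi$. Since $L$ is non-trivial, $F$ has genus $g\geq1$. Two pages of the open book form a Heegaard surface $\Sigma=F\cup\overline F$, and each handlebody is a copy of $F\times[0,1]$. The product disks over the $a_k$ in one handlebody, and over the $b_k$ in the other, have boundaries
\[\alpha_k=a_k\cup\overline{a_k},\qquad\beta_k=b_k\cup\overline{\phi(b_k)},\]
which we make transverse by a perturbation in $\overline F$. These disks cut each handlebody into two balls. The basepoints divide $L$ into four arcs, one on the boundary of each ball. So this is a diagram for $L$ adapted to $F$.

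It has only $N$ curves of each kind, so $T$ is spanned by the single generator $\{v_1,\dots,v_N\}$. Thus $T$ lies in the highest grading in which $\HFK(L)\otimes V$ is non-zero, namely $g$. Proposition~\ref{prop:knots} gives
\[\rank\HFK(L,g-1)+1=\dim H_*(C,\partial)\geq2.\]
Since $g-1=\frac{n-2-\chi(L)}2$ when $n=1$, the proof is complete.
\end{proof}

\section{A Rank Bound for Non-Fibered Knots}\label{sec:knots}

Proposition~\ref{prop:knots} makes no assumption on the complement of $F$. We close by applying it to an arbitrary knot.

\begin{theorem}\label{thm:knots}
If $K$ is a null-homologous knot of genus $g\geq1$ in a rational homology sphere, then
\[\rank\HFK(K,g-1)\geq\rank\HFK(K,g).\]
\end{theorem}

We quote two more facts. Let $F$ be a Seifert surface of genus $g$ and let $Y(F)$ be its sutured exterior. Then $\HFK(K,i)=0$ for $i>g$~\cite[Theorem 5.1]{OSknots}, and $\SFH(Y(F))\cong\HFK(K,g)$ over $\Z_2$~\cite[Theorem 1.5]{Juhasz}.

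\begin{proof}[Proof of Theorem~\ref{thm:knots}]
We first construct a diagram adapted to $F$. Choose a sutured Heegaard diagram $(\Sigma',\bal',\bbe')$ for $Y(F)$ with $\partial\Sigma'=K$, and put $\Sigma=F\cup\Sigma'$. Each side of $\Sigma$ is obtained from $F\times[0,1]$ by attaching one-handles along $F\times\{1\}$. The cocores of these handles are bounded by $\bal'$ on one side and by $\bbe'$ on the other.

Place the feet of the handles away from the $a_k$ on the first side and away from the $b_k$ on the second. Let $\alpha_k$ and $\beta_k$ be the boundaries of the product disks over $a_k$ and $b_k$ on the respective sides. Together with the cocores, these disks cut each side into two balls, exactly as in the fibered case. Hence $\bal=\bal'\cup\{\alpha_k\}$ and $\bbe=\bbe'\cup\{\beta_k\}$, made transverse in $\Sigma'$, give a diagram adapted to $F$.

The generators of $T$ are those of $(\Sigma',\bal',\bbe')$ with $v_1,\dots,v_N$ added. By~\eqref{eq:strips}, a domain $D$ counted by $\partial$ on $T$ vanishes on $F$. It has no corners on $\alpha_k$ and vanishes on both sides of $a_k$, so its boundary contains no part of $\alpha_k$. The same holds for $\beta_k$. Thus $D$ is a domain of the sutured diagram avoiding $\partial\Sigma'$. In the cylindrical formulation~\cite{Lipshitz}, the holomorphic curves representing any such domain are those of the sutured diagram together with trivial strips at the $v_k$. Consequently
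\[H_*(T,\partial)\cong\SFH(Y(F))\cong\HFK(K,g)\quad\text{over }\Z_2.\]

If this group vanishes, then $\HFK(K,g)$ also vanishes over $\Q$ and there is nothing to prove. Otherwise $T$ lies in the highest grading in which $\HFK(K;\Z_2)\otimes V$ is non-zero, which is $g$. The gradings of the generators do not depend on the coefficients. So over either field Proposition~\ref{prop:knots} gives
\[\rank\HFK(K,g-1)+\rank\HFK(K,g)=\dim H_*(C,\partial)\geq2\rank\HFK(K,g).\qedhere\]
\end{proof}

\end{document}
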